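# On the non-uniqueness and the topology of conformally compact Einstein 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a conformally compact Einstein metric on the 4-ball is not determined by its conformal infinity, even when the Yamabe constant is positive. For every $\ell$ there is an open set of positive conformal classes on $S^3$, each bounding at least $\ell$ non-isometric Einstein metrics on $B^4$. We also find all homeomorphism types of conformally compact Einstein 4-manifolds whose conformal infinity is a positive class on $S^3$. Both results come from inserting Taub–NUT spaces into a collapsing Einstein manifold at critical points of its Ernst potentials.

## 0. Introduction

The Dirichlet problem underlying the AdS/CFT correspondence asks for the Einstein metrics with a given conformal infinity. Let $X$ be a compact connected 4-manifold with boundary and $s$ a defining function. A metric $g$ on the interior is *conformally compact Einstein* if $\operatorname{Ric}=-3g$ and $s^2g$ extends to a smooth metric on $X$. We call $(X,g)$ a *filling* of the conformal class induced on $\partial X$, and we call this class *positive* if its Yamabe constant is positive. The renormalized volume of a filling satisfies Anderson's formula [A1]
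$$8\pi^2\chi(X)=\frac14\int_X|W|^2dv+6V_{\rm ren}.\tag{0.1}$$

Chang, Qing and Yang [CQY] proved that a filling of a positive class is a ball when $V_{\rm ren}>\frac{2\pi^2}{3}\chi(X)$. Their paper leads to two questions. One, which they mention explicitly, is whether the conformal infinity determines the filling. The other is what topology positivity allows when nothing is assumed about $V_{\rm ren}$.

Uniqueness fails on $S^2\times D^2$ by Hawking and Page [HP], and Anderson [A2] obtained further examples by Dehn filling. The central case is that of positive classes on $S^3$ and metrics on $B^4$. Here there is a theory of existence and compactness, begun by Anderson [A3] and developed by Chang and Ge [CG], Loren [Lo], and Mazurowski, Wang, Yao and Zhou [MWYZ]. Uniqueness holds for the round class [Q], [LQS] and near it [CGQ], and there are results for homogeneous classes [Li]. The possibility that it holds for generic positive classes is mentioned in [CS]. To our knowledge no conformal class on $S^3$, of any sign, was known to have two fillings on the ball.

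**Theorem A.** *For every $\ell$ there is a nonempty open set of smooth positive conformal classes on $S^3$, each of which has at least $\ell$ pairwise non-isometric fillings on $B^4$. For $\ell=3$ and any $\epsilon>0$, the set can be chosen so that the three fillings satisfy $|V_{\rm ren}|<\epsilon$.*

These fillings are nondegenerate in the sense of Section 1. The last assertion rules out a uniqueness theorem under the hypothesis $V_{\rm ren}>-\epsilon$. We do not decide whether uniqueness holds on the ball when $V_{\rm ren}>0$.

For the boundary $S^3$ we answer the second question up to homeomorphism.

**Theorem B.** *If $(X,g)$ fills a positive class on $S^3$, then $X\cup B^4$ is homeomorphic to*
$$S^4,\qquad \#_k(S^2\times S^2),\qquad\text{or}\qquad \#_a\mathbb{CP}^2\,\#_b\overline{\mathbb{CP}}{}^2.\tag{0.2}$$
*Conversely, the complement of a ball in each of these manifolds fills some positive class on $S^3$.*

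The first assertion follows readily from known results. The main new point is the existence of the spin examples. Ozuch [O] has recently constructed closed Einstein metrics on $\#_k(S^2\times S^2)$ by a different method.

The construction starts from a circle-invariant Einstein metric on $S^1\times B^3$ and shrinks the circle. Inserting a Taub–NUT space over one point of $B^3$ turns the manifold into $B^4$. The new conformal infinity can be prescribed independently of this point, and the Einstein equation can be solved when the point is a nondegenerate critical point of an Ernst potential. We then produce a metric with positive conformal infinity whose Ernst potential has three such points.

The reduction by a circle goes back to Ernst and to Gibbons and Hawking [GH]. Taub–NUT bubbles were used in hyperkähler collapse by Foscolo [Fo]. The critical point condition plays the role that Biquard's obstruction [B2] plays for Eguchi–Hanson bubbles. Our starting metric comes from the ansatz of Calderbank and Pedersen [CP], which was applied to other conformally compact metrics in [CS]. We also use the boundary connected sum of Mazzeo and Pacard [MP]. The global existence theory cited above is not used.

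Section 1 collects the linear theory and the connected sum. Section 2 proves the gluing theorem, and Section 3 constructs the metric to which it is applied. Theorems A and B are proved in Section 4.

## 1. Conformally compact Einstein manifolds

We write $\Delta=\operatorname{div}\nabla$ and $\beta h=\operatorname{div}h-\frac12d\operatorname{tr}h$. We let $\delta^*\xi$ be the symmetric part of $\nabla\xi$, and put $P=\nabla^*\nabla-2\mathring R$. When $\operatorname{Ric}=-3g$,
$$(\operatorname{Ric}+3g)'(h)=\tfrac12Ph+\delta^*\beta h,\qquad \beta P=(\nabla^*\nabla+3)\beta,\qquad 2\beta\delta^*=-(\nabla^*\nabla+3).\tag{1.1}$$
The $L^2$ kernel of $P$ consists of trace-free, divergence-free tensors. A filling is *nondegenerate* if this kernel is zero. Let $C^{l,\alpha}_\mu=s^\mu C^{l,\alpha}$, with Hölder norms taken in the complete metric. We use the following known facts.

**Theorem 1.1.** (a) [L, Theorem C] *For an asymptotically hyperbolic metric on $X$ and $0<\mu<3$, the operator $\Delta_L+6:C^{l+2,\alpha}_\mu\to C^{l,\alpha}_\mu$ is Fredholm of index zero, and its kernel is its $L^2$ kernel. It equals $P$ in the Einstein case. On 1-forms, $\nabla^*\nabla+3$ is an isomorphism between these spaces.*

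(b) [L, Theorem A and its proof], [B1] *If $g$ is a nondegenerate filling of $[\gamma]$, every $\gamma'$ that is $C^{2,\alpha}$-close to $\gamma$ is the conformal infinity of an Einstein metric $g'$ with $s^2g'$ close to $s^2g$ in $C^2(X)$.*

(c) [CDLS] *An Einstein metric on $X$ with a $C^2$ compactification and smooth conformal infinity has a smooth compactification, after a diffeomorphism that fixes the boundary.*

The metrics $g'$ in (b) are again nondegenerate, since invertibility of $P:H^2\to L^2$ is an open condition.

Wherever the curvature is close enough to $-1$, we have
$$\Delta|h|\ge-\tfrac{21}{10}|h|-|(\Delta_L+6)h|.\tag{1.2}$$
Since $\Delta s^\mu=(\mu(\mu-3)+o(1))s^\mu$, both $s^{3/2}$ and $s^{5/4}$ are strict supersolutions of $\Delta+\frac{21}{10}$ near the boundary.

Identify trace-free symmetric tensors with $\Lambda^+\otimes\Lambda^-$, and let $\Delta_H\ge0$ be the Hodge Laplacian on $\Lambda^+$-valued 2-forms. For an Einstein metric the curvature of $\Lambda^+$ is self-dual, so $\Delta_H=\nabla^*\nabla-2W^--4$ on $\Lambda^+\otimes\Lambda^-$. Therefore (compare [BR])
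$$P=\nabla^*\nabla-2-2W^+-2W^-=\Delta_H+2-2W^+.\tag{1.3}$$
In particular, *a half conformally flat filling is nondegenerate.*

**Lemma 1.2.** *The manifold $\mathbb{CP}^2\setminus B^4$ carries a nondegenerate filling of a positive class.*

*Proof.* We use the Taub-bolt metrics [PP]
$$\frac{dr^2}{\Phi}+\Phi(dt+2n\cos\theta\,d\phi)^2+(r^2-n^2)g_{S^2},\qquad \Phi=r^2+1-5n^2-\frac{M-\nu}{r-n}-\frac{M+\nu}{r+n}.$$
Here $n>0$ is small, $\nu=n-4n^3$, and $t$ has period $8\pi n$. The range of $r$ is $r\ge r_b=(1+\sqrt{1-48n^2+144n^4})/12n$, and $M$ is fixed by $\Phi(r_b)=0$. The conformal infinity is a Berger sphere with short fibres, so it is positive.

The largest eigenvalue of $W^\pm$ is $w^\pm=2(M\mp\nu)/(r\mp n)^3$. As $n\to0$ this equals $(1+o(1))(r_b/r)^3$, uniformly in $r$. Let $\tau$ be the distance to the bolt $\{r=r_b\}$. Since $r_b^{-2}\Phi(r_bx)\to x^2-x^{-1}$ smoothly, for each $\epsilon>0$ we have $w^+\le1-c_\epsilon$ on $\{\tau\ge\epsilon\}$, with $c_\epsilon>0$ independent of small $n$.

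Suppose $Ph=0$ and $\|h\|_{L^2}=1$. By (1.3), $\|\nabla h\|_{L^2}\le3$ and $\int(1-w^+)|h|^2\le0$. The area of the level sets of $\tau$ increases, so $\Delta\tau\ge0$. Applying the divergence theorem to $|h|^2\min(\tau,\epsilon)\nabla\tau$ gives $\int_{\tau<\epsilon}|h|^2\le6\epsilon$. For $\epsilon=1/12$ we obtain $\int(1-w^+)|h|^2\ge c_\epsilon/2-o(1)$, a contradiction. ∎

The next statement is essentially the theorem of [MP]. We sketch the standard parts and give the linear estimate, because we need the glued conformal class to be independent of the fillings.

**Proposition 1.3.** *Let $\gamma_1,\dots,\gamma_\ell$ be metrics in positive classes on closed 3-manifolds, flat near the points where a connected sum is to be formed. There are positive classes $[\gamma_\epsilon]$ on the connected sum, depending only on these data, with the following property. If $(X_i,g_i)$ are nondegenerate fillings of $[\gamma_i]$, then for all small $\epsilon$ the class $[\gamma_\epsilon]$ has a nondegenerate filling $g_\epsilon$ on the boundary connected sum of the $X_i$, and*
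$$\lim_{\epsilon\to0}\int|W_{g_\epsilon}|^4dv=\sum_i\int|W_{g_i}|^4dv.\tag{1.4}$$

*Proof.* We describe one neck; the others are treated simultaneously. Use flat boundary coordinates $y_i$ and geodesic defining functions $s_i$, and put $w_i=(s_i,y_i)$. In a half ball, $g_i=s_i^{-2}|dw_i|^2+O(s_i^3)$. Remove $\{|w_i|\le\epsilon/2\}$ and identify the half annuli $\{\epsilon/2<|w_i|<2\epsilon\}$ by the hyperbolic isometry $w_2=\epsilon^2w_1/|w_1|^2$. On the boundary this defines $[\gamma_\epsilon]$.

For positivity, solve $(-8\Delta+R)v_i=1$ with $v_i>0$. Continue $v_1$ through the neck as the conformal density $\epsilon|y_2|^{-1}v_1(\epsilon^2y_2/|y_2|^2)$, and cut it off in a fixed annulus on the second manifold. Do the same for $v_2$. The cutoff errors are $O(\epsilon)$, so the sum is a positive strict supersolution of the conformal Laplacian.

Patch $g_1$ and $g_2$ on the half annulus. Continue $s_1^{3/2}$ through the neck by $s_1=\epsilon^2s_2/|w_2|^2$, cut it off in a fixed half annulus, and treat $s_2^{3/2}$ likewise. Let $\varpi$ be the sum. The patched metric has uniformly bounded geometry, and $\operatorname{Ric}+3g=O(\epsilon^{3/2}\varpi)$ with derivatives. Outside fixed compact subsets of the interiors of the $X_i$, (1.2) holds and $\Delta\varpi\le-\frac{11}5\varpi$.

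We claim that $\sup|h|/\varpi\le C\sup|(\Delta_L+6)h|/\varpi$ on $\varpi C^{2,\alpha}$, uniformly in $\epsilon$. Otherwise there is a sequence with $\epsilon\to0$ for which the left side is $1$ and the supremum on the right tends to $0$. By the maximum principle, with the exponent $5/4$ providing a barrier at infinity, $|h|/\varpi$ is close to $1$ somewhere in the fixed compact sets. A limit is then a nonzero solution of $Ph=0$ on some $X_i$ with $|h|\le s_i^{3/2}$. This contradicts Theorem 1.1(a).

Thus $\Delta_L+6:\varpi C^{2,\alpha}\to\varpi C^{0,\alpha}$ is uniformly invertible. A contraction solves the Bianchi-gauged Einstein equation with a correction of norm $O(\epsilon^{3/2})$. The solution is Einstein [B1], and it is nondegenerate by the uniform estimate. The error and the quadratic terms are $O(s^3)$, so the correction lies in $C^{2,\alpha}_{5/2}$ and Theorem 1.1(c) applies. Finally, $|W_{g_\epsilon}|\le C\varpi$ and $\varpi\le Cs_i^{3/2}$ on the part coming from $X_i$. Hence (1.4) follows by dominated convergence. ∎

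The flatness hypothesis can always be arranged. After a conformal change, a metric on a 3-manifold is $|dy|^2+O(|y|^3)$ near each of finitely many given points. Cutting off the remainder is a $C^{2,\alpha}$-small change. Positivity persists under it, and by Theorem 1.1 so does any finite collection of nondegenerate fillings.

## 2. Insertion of Taub–NUT spaces

Consider a metric
$$g=V^{-1}(dt+A)^2+Vk,\qquad B=dA,\qquad\omega=V^{-2}{*B},\tag{2.1}$$
where $V$, $A$ and the metric $k$ are defined on an oriented 3-manifold. All three-dimensional operations refer to $k$. For any triple $(V,k,B)$, with $B$ not necessarily closed, set
$$\begin{aligned}T&=\operatorname{Ric}_k+\tfrac12V^2\omega\otimes\omega-\tfrac12V^{-2}dV\otimes dV+6Vk,& F&=d\omega,\\ Q_0&=-V^{-1}\Delta\log V-V|\omega|^2-6,&\Lambda&=dB.\end{aligned}\tag{2.2}$$
Suppose $B=dA$, and let $S=\operatorname{Ric}_g+3g$ and $\mathbf n=V^{1/2}\partial_t$. The submersion formulas give
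$$Q_0=-2S(\mathbf n,\mathbf n),\qquad T=S^{\rm hor}+S(\mathbf n,\mathbf n)Vk,\qquad V^{1/2}{*F}=\pm2S(\mathbf n,\cdot)^{\rm hor},\tag{2.3}$$
with a fixed sign. So the Einstein equation says that the four quantities in (2.2) vanish.

For $\sigma=\pm1$ put $e=\sigma\omega+d(1/V)$ and $J=dV+V^2e$, so that $B=\sigma{*J}$. Let $Q_\sigma=Q_0+\sigma V^{-2}{*\Lambda}$, and write $e\odot dV=\frac12(e\otimes dV+dV\otimes e)$. Then
$$\begin{aligned}T&=\operatorname{Ric}_k+e\odot dV+\tfrac12V^2e\otimes e+6Vk,&F&=\sigma\,de,\\ Q_\sigma&=\operatorname{div}e-V|e|^2-6,&{*\Lambda}&=\sigma\operatorname{div}J.\end{aligned}\tag{2.4}$$
These expressions are polynomial in $V$. This will let us treat a pole $m/r$ of $V$, placed at a zero of $e$, as a small perturbation in spaces that do not depend on $m$.

Applying $\beta$ to the formula for $T$ in (2.4) gives, for every triple,
$$2\beta T=Q_\sigma dV+\sigma({*\Lambda})e+\sigma\iota_JF=Q_0\,dV+({*\Lambda})\omega+V^2\iota_\omega F,\qquad dF=0.\tag{2.5}$$
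When $\Lambda=0$ this is the four-dimensional Bianchi identity. More precisely, if any invariant tensor $S$ is related to $(T,Q_0,F)$ by (2.3), the submersion formulas give
$$2\beta T-Q_0\,dV-V^2\iota_\omega F=2V(\beta_gS)^{\rm hor},\qquad {*dF}=\pm2V^{1/2}(\beta_gS)(\mathbf n).\tag{2.6}$$
For an Einstein metric over a simply connected base we have $e=dE_\sigma$. The functions $E_\pm$ are the *Ernst potentials*, and
$$\Delta E_\pm=V|dE_\pm|^2+6.\tag{2.7}$$

Now let $H$ be the closed 3-ball. Let $g_0$ be a nondegenerate filling on $S^1\times H$ that is invariant under rotation of the circle, with data $(V_0,k_0,B_0)$. Fix an invariant representative $\gamma_0=v_\infty^{-1}(dt+a_\infty)^2+k_\infty$ of its conformal infinity, and a 2-form $b_\infty$ on $\partial H$ with integral $-4\pi$.

For $m>0$ and an integer $\bar\sigma$, let $\gamma_{m,\bar\sigma}$ be given by the same formula as $\gamma_0$, on the circle bundle over $\partial H$ for which $t$ has period $4\pi m$ and the connection has curvature $da_\infty+m\bar\sigma b_\infty$. When $\bar\sigma=1$, this is a metric on $S^3$.

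**Theorem 2.1.** *Let $p_1,\dots,p_N$ be distinct interior points of $H$, where $p_j$ is a nondegenerate critical point of $E_{\sigma_j}$. Put $\bar\sigma=\sum\sigma_j$. For all small $m>0$ the class $[\gamma_{m,\bar\sigma}]$ has a nondegenerate filling $(X,g_m)$.*

*The manifold $X$ has a circle action with quotient $H$. The action is free apart from one fixed point over each $p_j$, around which it has Chern number $-\sigma_j$. As $m\to0$,*
$$m^2\sup|W_{g_m}|\to c_0\max_jV_0(p_j),\qquad\int|W_{g_m}|^2dv\to32\pi^2N,\tag{2.8}$$
*where $c_0>0$ is a universal constant.*

We first adjust the data at infinity. In the geodesic collar of $(g_0,\gamma_0)$ put
$$G_m=s^{-2}\big(ds^2+\gamma_{m,\bar\sigma}-s^2\mathsf S_m\big),$$
where $\mathsf S_m$ is the Schouten tensor of $\gamma_{m,\bar\sigma}$. By the Fefferman–Graham expansion, $G_m$ is Einstein up to $O(s^3)$ and $g_0-G_0=O(s^3)$.

Add to $(V_0,k_0,B_0)$ the difference between the data of $G_m$ and those of $G_0$. Cut off the differences in $V$ and $k$ inside the collar. Extend the difference in $B$ as a closed form on $H\setminus\{p_j\}$ with flux $-4\pi m\sigma_j$ around $p_j$; this is possible because $\sum\sigma_j=\bar\sigma$. We obtain triples $(V_m,k_m,B_m)$ that depend smoothly on $m$ and equal the given one at $m=0$.

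Choose coordinates $y$ centred at $p_j$ with $k_0(p_j)=|dy|^2$, and put $r=|y|$. Take closed coordinate balls $D_j\subset\operatorname{int}D_j'$, with the $D_j'$ disjoint from one another and from the collar. Let $\chi_j$ be supported in $\operatorname{int}D_j$ and equal to $1$ near $p_j$.

Let $C^{l,\alpha}[\tau]$ denote the tensors on $H\setminus\{p_j\}$ that lie in $C^{l,\alpha}_{5/2}$, for the metric $V_0k_0$, away from the $p_j$, and are $O(r^\tau)$ in the scale-invariant $C^{l,\alpha}$ norm near them. Let $\mathcal U$ be the Banach space of $u=(v,\kappa,\psi_j,a,b)$ with
$$V_0^{-1}v\in C^{3,\alpha}[-\tfrac14],\quad V_0\kappa\in C^{3,\alpha}[\tfrac34],\quad\psi_j\in C^{2,\alpha}[\tfrac34],\quad V_0^{-1/2}a\in C^{3,\alpha}_{5/2}(H).$$
Here $\psi_j$ is a 1-form on $D_j$ and $a$ is a 1-form on $H$. The last entry $b$ is a $C^{2,\alpha}$ 2-form that is supported in $\bigcup D_j'$ and closed outside $\bigcup D_j$. To small $(m,u)$ we associate
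$$\begin{gathered}V=V_m+m\sum\chi_j/r+v,\qquad k=k_m+\kappa,\\ B=\Big(1-\sum\chi_j\Big)(B_m+da+b)+\sum\chi_j\sigma_j*\big(dV+V^2(dE_{\sigma_j}+\psi_j)\big).\end{gathered}\tag{2.9}$$
This parametrization is redundant, which is harmless because only surjectivity will be needed.

Put $Q=Q_0+\sum\chi_j\sigma_jV^{-2}{*\Lambda}$ and $\mathcal E_m(u)=(T,Q,F,\Lambda)$. Near $p_j$ these quantities are defined by (2.4) with $e=dE_{\sigma_j}+\psi_j$, whatever the sign of $V$. Let $\mathcal Y$ be the space of quadruples with
$$T\in C^{1,\alpha}[-\tfrac54],\qquad Q,\ V_0F\in C^{1,\alpha}[-\tfrac14],\qquad\Lambda\in C^{1,\alpha}[-\tfrac94],$$
where $\Lambda$ is supported in $\bigcup D_j$ and has integral zero on each $D_j$. Let $\mathcal Z$ be the space of pairs $(Z_1,Z_2)$, a 1-form and a 3-form, with $V_0^{-1}Z_1\in C^{0,\alpha}[-\frac94]$ and $V_0Z_2\in C^{0,\alpha}[-\frac54]$. Taking left side minus right side in (2.5), with coefficients from (2.9), defines linear operators $\mathcal B_{m,u}$ on $\mathcal Y$ such that
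$$\mathcal B_{m,u}\,\mathcal E_m(u)=0.\tag{2.10}$$

**Lemma 2.2.** *Near $(0,0)$, the map $\mathcal E$ is $C^1$ with values in $\mathcal Y$, and $\mathcal B_{m,u}:\mathcal Y\to\mathcal Z$ is continuous in operator norm.*

*Proof.* Near infinity this follows from (2.3), (2.6) and the $O(s^3)$ error. Near $p_j$ we have $V=O(r^{-1})$ and $k-|dy|^2=O(r^{3/4})$. Because $p_j$ is a critical point, we also have $e=O(r^{3/4})$. Hence
$$\begin{gathered}\operatorname{Ric}_k,\ e\odot dV,\ V^2e\otimes e,\ Vk=O(r^{-5/4}),\\ \nabla e,\ V|e|^2=O(r^{-1/4}),\\ \Delta r^{-1},\ \Delta v,\ \operatorname{div}(V^2e)=O(r^{-9/4}).\end{gathered}$$
Likewise, for an element of $\mathcal Y$ the terms $\beta T$, $Q\,dV$, $({*\Lambda})e$ and $\iota_JF$ are $O(r^{-9/4})$. Multiplication is continuous on the weighted spaces, so the dependence on $(m,u)$ is smooth.

The flux of $B$ through $\partial D_j$ is $-4\pi m\sigma_j$, and its flux through $\{r=\epsilon\}$ is $-4\pi m\sigma_j+O(\epsilon^{3/4})$. Thus $\int_{D_j}\Lambda=0$. ∎

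Write $\mathcal L=D\mathcal E_0(0)$ and $\mathcal B=\mathcal B_{0,0}$. By (2.10), $\mathcal B\mathcal L=0$.

**Lemma 2.3.** *The range of $\mathcal L$ is $\ker\mathcal B$, and $\mathcal B$ is onto.*

*Proof.* For $\tau\notin\mathbb Z$, the flat Laplacian from weight $\tau$ to weight $\tau-2$ on a punctured ball has a bounded right inverse. By scaling, the bound does not depend on the radius. Let $Y=(T,Q,F,\Lambda)\in\ker\mathcal B$.

*Step 1. Modulo the range of $\mathcal L$, we can make $Y$ smooth near each $p_j$.*

Solve $\Delta\zeta=F$ in the flat metric with $\zeta=O(r^{7/4})$. Since $dF=0$, the form $d\zeta$ is harmonic and bounded, hence smooth. So $\psi^0=-\sigma_jd^*\zeta$ is $O(r^{3/4})$, and $\sigma_jd\psi^0-F$ is smooth.

Put $\psi_j=\psi^0+d\varphi$. With primes denoting the linearization of (2.4), consider the system
$$T'-\delta^*\beta\kappa=T,\qquad Q'=Q,\qquad\Lambda'=\Lambda$$
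for $(\kappa,\varphi,v)$ of weights $(\frac34,\frac74,-\frac14)$. Its leading part is the flat operator $(-\frac12\Delta\kappa,\Delta\varphi,\sigma_j\Delta v)$. Every other term in the unknowns gains at least one power of $r$ in these weights. A Neumann series therefore solves the system on a small ball.

Cut off the solution and subtract its image from $Y$. Near $p_j$ the remainder is $(-\delta^*\xi,0,F_1,0)$, where $F_1$ is smooth and $\xi=\beta\kappa=O(r^{-1/4})$. The remainder lies in $\ker\mathcal B$, so $\Delta\xi+\operatorname{Ric}_{k_0}\xi$ agrees with a smooth form on the punctured ball. Since $\nabla\xi=O(r^{-5/4})$, this equation holds weakly across $p_j$. Hence $\xi$ is smooth.

*Step 2. We solve with a variation that is regular at the $p_j$.*

Now $\Lambda$ is $C^{1,\alpha}$, supported in $\bigcup D_j$, and of integral zero on each $D_j$. Hence $\Lambda=db$ for some $b$ as in the definition of $\mathcal U$. Indeed, the primitive given by the Newtonian potential is exact on $D_j'\setminus D_j$ and can be cut off there.

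After subtracting the effect of the variation $B'=b$, we may assume $\Lambda=0$. By (2.3) and (2.6), what remains is an invariant tensor $S\in C^{1,\alpha}_{5/2}$ on $S^1\times H$ with $\beta_{g_0}S=0$. Since $g_0$ is nondegenerate, there is a unique $h\in C^{3,\alpha}_{5/2}$ with $\frac12Ph=S$, and it is invariant. By (1.1), $\beta h=0$, so $(\operatorname{Ric}+3g)'(h)=S$.

Writing $h$ in the form (2.1), we find that $Y$ is produced by a variation $(v,\kappa,da+b)$ of $(V,k,B)$ that is regular across the $p_j$.

*Step 3. We normalize this variation at the $p_j$.*

We may add the Lie derivative of $(V_0,k_0,B_0)$ along any compactly supported vector field $Z$. This changes the variation $e'$ of $e$ at $p_j$ by $\nabla^2E_{\sigma_j}(Z(p_j),\cdot)$. The Hessian is invertible, so we can choose $Z(p_j)$ to make $e'(p_j)=0$. We then choose $\nabla Z(p_j)$ to make $\kappa(p_j)=0$. With $\psi_j=e'|_{D_j}$ we obtain $u\in\mathcal U$ with $\mathcal Lu=Y$.

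It remains to show that $\mathcal B$ is onto. Given an element of $\mathcal Z$, solve near $p_j$ with $Q=\Lambda=0$, $F=*d\varphi$ and $T=\delta^*\xi$, where $\varphi$ and $\xi$ have weights $\frac34$ and $-\frac14$. The equations for $\varphi$ and $\xi$ are again perturbed Laplace equations. After cutting off, the remainder vanishes near the $p_j$. By (2.6) it corresponds to an invariant 1-form in $C^{0,\alpha}_{5/2}$ on $S^1\times H$. This form is in the range of $\beta_{g_0}\delta^*$, by (1.1) and Theorem 1.1(a). ∎

The next step is an elementary Banach space version of the implicit function theorem for exact sequences [H].

**Lemma 2.4.** *For small $m$ there is $u_m=O(m)$ with $\mathcal E_m(u_m)=0$. The range of $D\mathcal E_m(u_m)$ is $\ker\mathcal B_{m,u_m}$.*

*Proof.* By Lemma 2.3 and the open mapping theorem, for each $Y\in\mathcal Y$ there is $u'$ with $\|u'\|\le C\|Y\|$ and $\|Y-\mathcal Lu'\|\le C\|\mathcal BY\|$. If $(m,u)$ is small and $\mathcal B_{m,u}Y=0$, the last bound is at most $\frac14\|Y\|$.

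By (2.10) we may take $Y=\mathcal E_m(u)$, and we get $\|\mathcal E_m(u-u')\|\le\frac12\|\mathcal E_m(u)\|$. Since $\mathcal E_m(0)=O(m)$, iteration from $u=0$ converges to the required $u_m$. For $Y\in\ker\mathcal B_{m,u_m}$, the element $Y-D\mathcal E_m(u_m)u'$ lies in the same kernel and has norm at most $\frac12\|Y\|$. Iterating proves the second assertion. ∎

*Proof of Theorem 2.1.* Take $m>0$ small and $u=u_m$ in (2.9). Then $V>0$, because $v=O(mr^{-1/4})$ near the $p_j$. The form $B$ is closed, with periods in $4\pi m\mathbb Z$. So (2.1), with $t$ of period $4\pi m$, defines an Einstein metric $g_m$ on a circle bundle over $H\setminus\{p_j\}$. Near infinity it differs from $G_m$ by a tensor in $C^{3,\alpha}_{5/2}$. It therefore has a $C^2$ compactification with conformal infinity $[\gamma_{m,\bar\sigma}]$.

*The fixed points.* Near $p_j$, compare $g_m$ with the Taub–NUT metric $\hat g$ whose data are
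$$\hat V=V_0(p_j)+m/r,\qquad \hat k=|dy|^2,\qquad\hat B=\sigma_j{*_{\hat k}}d\hat V.$$
This metric extends smoothly over a point at $r=0$. From (2.9),
$$V-\hat V=O(r+mr^{-1/4}),\qquad k-\hat k=O(r+mr^{3/4}),\qquad B-\hat B=O(1+mr^{-5/4}).$$
Radial integration gives $A-\hat A=O(r+mr^{-1/4})$ in a suitable gauge. Therefore
$$\big(r(r+m)\big)^{i/2}\,|\hat\nabla^i(g_m-\hat g)|_{\hat g}\le Cr^{3/4},\qquad i=0,1,2,\tag{2.11}$$
uniformly in $m$.

The $\hat g$-distance to the added point is asymptotic to $2\sqrt{mr}$. So $g_m$ extends over this point as a $W^{2,p}$ metric for every $p<8$. Being Einstein, it is smooth in harmonic coordinates, here and elsewhere [DK]. By Theorem 1.1(c), $(X,g_m)$ is a filling.

The metric $\hat g$ is $m^2/V_0(p_j)$ times a fixed Taub–NUT metric, and $\int|W_{\hat g}|^2=32\pi^2$. By (2.11), the curvatures of $g_m$ and $\hat g$ differ by $O(r^{-1/4}(r+m)^{-1})$. This difference has squared $L^2$ norm $O(m)$, and it is $o(m^{-2})$ for $r\ge m$. On $\{r\le2m\}$ the metrics $m^{-2}g_m$ converge to Taub–NUT in $W^{2,p}$, so by elliptic regularity their curvatures converge uniformly on $\{r\le m\}$. Away from the $p_j$, the curvature is bounded and contributes $O(m)$ to $\int|W|^2$. This proves (2.8).

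*Nondegeneracy for invariant tensors.* Let $S$ be an invariant element of the $L^2$ kernel of $P$. It is bounded at the fixed points and is $O(s^{5/2})$ at infinity. By (2.3), (2.6) and Schauder estimates, it defines an element $(T,Q,F,0)$ of $\ker\mathcal B_{m,u_m}$, with $T=O(r^{-1})$ and $Q,F=O(1)$.

By Lemma 2.4 this element is $D\mathcal E_m(u_m)u$ for some $u$. The corresponding variation of $B$ is closed, equals $da$ near infinity, and is $O(r^{-5/4})$ near the $p_j$. So it has a primitive that equals $a$ near infinity and is $O(r^{-1/4})$ near the $p_j$.

We obtain a tensor $h$ with $\frac12Ph+\delta^*\beta h=S$. It is $O(s^{5/2})$ at infinity and $O(\operatorname{dist}^{3/2})$ at the fixed points, with the corresponding bounds on two derivatives. Pairing with $S$ and integrating by parts gives $\|S\|_{L^2}^2=0$.

*Nondegeneracy for the other tensors.* Suppose that along a sequence $m\to0$ there are elements $h_m$ of the $L^2$ kernel whose average over the circle is zero. Extend $s$ to a positive function on the interior of $H$, and normalize so that $\max s^{-3/2}|h_m|=1$. By (1.2), the maximum is attained at points $x_m$ lying over a fixed compact subset of the interior of $H$.

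By (2.9) and (2.11), a subsequence of $(X,m^{-2}g_m,x_m)$ converges, together with the circle action, to Taub–NUT or to a flat $\mathbb R^3\times S^1$. In the limit we get a nonzero bounded trace-free solution of $Ph=0$ with average zero. Take a nonzero Fourier component, so that $\mathcal L_Kh=inh$ with $n\ne0$, where $K$ generates the action.

In the flat case, $\Delta_{\mathbb R^3}h=ch$ with $c>0$, so $h=0$. On Taub–NUT, $\Lambda^+$ has an invariant parallel frame, and $h$ is a triple of harmonic 2-forms $\phi$. At infinity $|K|$ tends to a constant, while $\nabla K$ and the curvature tend to zero. Hence $\Delta|\phi|^2\ge c|\phi|^2$ outside a compact set, and $\phi$ decays exponentially. It is therefore closed and coclosed. But then $in\phi=d\iota_K\phi$, and integration by parts gives $\phi=0$. Both cases are contradictory, so $g_m$ is nondegenerate. ∎

## 3. An Ernst potential with three critical points

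**Theorem 3.1.** *There is a circle-invariant nondegenerate filling on $S^1\times H$ with the following properties.*

(a) *Its conformal infinity contains an invariant metric of positive scalar curvature.*

(b) *$E_+$ has three nondegenerate critical points, at which $V_0$ takes distinct values.*

(c) *$E_-$ has a nondegenerate critical point.*

We use the theorem of Calderbank and Pedersen [CP] in the following form. Let $z=\eta+i\rho$ with $\rho>0$, and suppose that
$$f_{\rho\rho}+f_{\eta\eta}=f_\rho/\rho,\qquad f>0,\qquad G:=|\nabla f|^2-ff_\rho/\rho>0.\tag{3.1}$$
Then
$$g=f^{-2}\big(G|dz|^2+G^{-1}|\Theta|^2\big),\qquad\Theta=f\,dt-(f_\eta-if_\rho)(d\phi+z\,dt),\tag{3.2}$$
is half conformally flat with $\operatorname{Ric}=-3g$. The eigenfunction used in [CP] is $\rho^{-1/2}f$. Writing $f=1-\rho^2U$, the equation in (3.1) says that $U$ is harmonic on $\mathbb R^4\times\mathbb R$, where $\rho$ is the radius in $\mathbb R^4$.

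Put $L=\frac{11}{10}$. Let $O$ be obtained from the half strip $\{\rho\ge1,\ |\eta|\le L\}$ by rounding its two corners. We require that $O$ be closed, convex and symmetric in $\eta$, with smooth boundary $\Gamma$, and that it contain both $\{\rho\ge1,\ |\eta|\le1\}$ and $\{\rho\ge L,\ |\eta|\le L\}$. Let $\Omega=\{\rho\ge0\}\setminus O$.

By exhaustion in $\mathbb R^5$ there is a harmonic function $U$ on $\Omega$ with $U=\rho^{-2}$ on $\Gamma$ and $0<U<\min(1,\rho^{-2})$ in $\Omega$. Then $f=1-\rho^2U$ is positive in $\Omega$, equals $1$ on the axis $\rho=0$, and vanishes on $\Gamma$.

The function $|z|$ solves the equation in (3.1) and tends to infinity. So bounded solutions obey the maximum principle on unbounded domains. In particular $f$ is even in $\eta$. We also get two comparisons.

- Let $\theta$ be the angle from the positive $\eta$ direction, measured at a point of the axis. If the wedge $\{\theta<\theta_0\}$ lies in $\Omega$, then on this wedge
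$$f\ge\frac{\cos\theta-\cos\theta_0}{1-\cos\theta_0}.\tag{3.3}$$

- If the ray $\{\eta=\eta_1,\ \rho\ge\rho_1\}$ lies in $O$, then
$$f\le\rho_1^{-1}\operatorname{Im}\sqrt{\rho^2+(\eta-\eta_1+i\rho_1)^2}.\tag{3.4}$$
Here the root has nonnegative imaginary part. The right side is a solution off the ray, vanishes on the ray, and equals $1$ on the axis.

**Lemma 3.2.** *For this $f$, with $t\in\mathbb R$ and $\phi$ of period $2\pi$, the metric (3.2) has a smooth conformal compactification on $\mathbb R\times H$ that is invariant under $\partial_t$ and $\partial_\phi$. Moreover, $U_\eta<0$ in $\Omega\cap\{\eta>0\}$, and $\rho f_\eta$ is nonincreasing along the ray $\{\eta=L,\ \rho\ge L\}$.*

*Proof.* First consider the end $\eta\ge L$. A substitution shows that (3.1) and (3.2) keep their form under
$$\tilde z=1/(\bar z-L),\qquad\tilde f=|\tilde z|f,\qquad\tilde t=\phi+Lt,\qquad\tilde\phi=t.$$
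By (3.3) with vertex $z=L$ and $\theta_0=\pi/2$, we have $\cos\theta\le f\le1$ on this end. So $\tilde f=\tilde\eta+\tilde\rho^2\tilde U$, where $\tilde U$ is harmonic in $\mathbb R^5$ and $0\le\tilde U\le1/|\tilde z|$.

Near the origin $\tilde U$ vanishes on $\tilde\eta=0$. Its odd reflection has a removable singularity, so $\tilde U$ is smooth. In particular $|\nabla f|=O(\rho|z|^{-2})$ at infinity. The other end is symmetric.

The function $f_\rho/\rho$ is harmonic on $\mathbb R^2\times\mathbb R$. It is nonpositive on $\Gamma$ and tends to zero at infinity, so it is negative in $\Omega$. Together with the Hopf lemma, this gives $G>0$ on $\overline\Omega$.

Similarly, $f_\eta\ge0$ for $\eta\ge0$, since this holds on the boundary of that part of $\Omega$. The strong maximum principle then gives $U_\eta<0$ for $\eta>0$.

The bounded solution $\rho f_\rho+(\eta-L)f_\eta$ is nonpositive on the boundary of the quadrant $\{\eta\ge L\}$, hence inside it. It vanishes on the ray $\{\eta=L,\ \rho\ge L\}$. Its $\eta$-derivative there is $(\rho f_\eta)_\rho$, which is therefore nonpositive.

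It remains to check smoothness where a circle collapses. With $\vartheta=d\phi+\eta\,dt$,
$$\operatorname{Re}\Theta=(f-\rho f_\rho)dt-f_\eta\vartheta,\qquad\operatorname{Im}\Theta=f_\rho\vartheta-\rho f_\eta dt.\tag{3.5}$$
Near the axis $f$ is a smooth function of $(\rho^2,\eta)$ and $f_\eta=O(\rho^2)$. Both $G$ and $-f_\rho/\rho$ equal $2U+O(\rho^2)$. Hence $g$ is smooth in the coordinates $(\rho e^{i\phi},\eta,t)$.

In the inverted chart, $\tilde G=1-2\tilde\eta\tilde U+O(\tilde\rho^2)$. The coefficients of $d\tilde t$ in the two forms (3.5) are $O(\tilde\rho^2)$ and $-\tilde\rho(\tilde G+O(\tilde\rho^2))$. Hence $\tilde f^2g$ is a smooth metric in $(\tilde\rho e^{i\tilde t},\tilde\eta,\tilde\phi)$ near the origin, and $\tilde f$ is a defining function there. Along $\Gamma$, the function $f$ is itself a defining function.

The level sets of $t$ are obtained by rotating $\overline\Omega$ about the axis and adding the two points $\tilde z=0$. They are closed 3-balls. ∎

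**Lemma 3.3.** *The conformal infinity contains a metric of positive scalar curvature that is invariant under $\partial_t$ and $\partial_\phi$.*

*Proof.* Let $dl$ be Euclidean arclength on $\Gamma$. Away from the two poles, the conformal infinity is represented by
$$\hat\gamma=dx^2+\rho^{-1}|d\phi+z\,dt|^2,\qquad dx=\rho^{-1/2}|\nabla f|\,dl.$$
The torus part has determinant one, and $z$ moves in the hyperbolic plane with speed $\rho^{-1/2}|\nabla f|^{-1}$. So $\hat\gamma$ has scalar curvature $-8q$, where
$$q=\frac1{16\rho|\nabla f|^2}.$$
On invariant functions the conformal Laplacian is $-8(u''+qu)$.

Measure $x$ from the end $\rho=\infty$ of the upper half of $\Gamma$. Let $x_0$ correspond to $(\rho,\eta)=(L,L)$, let $x_1$ correspond to $(1,0)$, and let $\Gamma_0$ be the arc between these points. We claim that
$$q\le\frac1{4x^2}\ \text{ on }(0,x_0],\qquad x_0+x_1<12,\qquad\int_{x_0}^{x_1}q\,dx<\frac1{12}.\tag{3.6}$$

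On the straight part of $\Gamma$, the monotonicity of $\rho f_\eta$ gives $x=\int_\rho^\infty f_\eta\rho^{-1/2}d\rho\le2\rho^{1/2}f_\eta$. This is the first inequality.

By (3.4), $f_\eta\le(\rho^2-L^2)^{-1/2}$ on the straight part. Hence
$$x_0\le\int_L^\infty\frac{d\rho}{\rho\sqrt{\rho-L}}\le\pi.$$
On the axis $2U\le2$, and (3.3) gives $2U\le(\eta-L)^{-2}$ for $\eta>L$. Integrating $\operatorname{div}(\rho^{-1}\nabla f)=0$ over $\Omega\cap\{\eta>0\}$, we find
$$\int_{\Gamma_0}\rho^{-1}|\nabla f|\,dl\le\int_0^\infty2U(0,\eta)\,d\eta\le2L+3.$$
Thus $x_1-x_0\le\sqrt L(2L+3)<5.5$, and $x_0+x_1<2\pi+5.5<12$.

At a point of $\Gamma_0$ whose tangent line is $\rho=1$, the inequality $f\ge1-\rho^2$ gives $\rho|\nabla f|\ge2$. At any other point of $\Gamma_0$, convexity of $O$ shows that the tangent line bounds a wedge in $\Omega$ with $\theta_0\le\pi/2$. Then (3.3) gives $\rho|\nabla f|\ge1+\cos\theta_0\ge1$. So $q\,dx\le dl/16$ on $\Gamma_0$. This arc has length at most $2L-1=\frac65$, and $\frac{6}{80}<\frac1{12}$. This proves (3.6).

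Now make $t$ periodic, and take a smooth invariant representative of the conformal infinity. The first eigenfunction of its conformal Laplacian is invariant. It gives a smooth metric $u^4\hat\gamma$ whose scalar curvature has the sign of the first eigenvalue. Suppose this sign is not positive, so that $u''+qu\ge0$.

In the inverted chart $\rho^{-1}\hat\gamma$ is smooth, and $x=2\rho^{-1/2}(1+O(\rho^{-2}))$. Hence $x(u/\sqrt x)'\to0$ as $x\to0$. On $(0,x_0]$ the derivative of this quantity is $\sqrt x\,(u''+u/4x^2)\ge0$. Therefore $p=u'/u$ satisfies $p(x_0)\ge1/(2x_0)$.

We also have $p'\ge-p^2-q$. By (3.6), the function
$$p_0=\frac1{x+x_0}-\int_{x_0}^xq$$
is positive on $[x_0,x_1]$, and so $p_0'\le-p_0^2-q$ there. Comparison gives $p(x_1)\ge p_0(x_1)>0$. The same argument from the other pole gives the opposite sign for $u'(x_1)$, a contradiction. ∎

*Proof of Theorem 3.1.* Let $K=\partial_t+c\,\partial_\phi$, where $c$ will be chosen below, and divide $\mathbb R\times H$ by the time-one flow of $K$. The result is a filling on $S^1\times H$, with circle action generated by $K$. It is nondegenerate by (1.3), and (a) follows from Lemma 3.3.

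Use $t$ and $\phi'=\phi-ct$ as coordinates, so that $\vartheta=d\phi'+(\eta+c)dt$. Put $\lambda(\eta)=1/(2U(0,\eta))$. By (3.5), along the axis $V_0=1/\lambda$, and $k_0$ agrees there with the Euclidean metric $d\rho^2+\rho^2d\phi'^2+d\eta^2$. Also
$$A=\big(\rho^2(U_\eta+4(\eta+c)U^2)+O(\rho^4)\big)d\phi'.$$
For one orientation of $H$ it follows that $\omega=(\lambda'-2(\eta+c))d\eta$ on the axis. With $\Psi=\lambda-\frac12\eta^2$, we obtain
$$dE_+=2(\Psi'-c)\,d\eta,\qquad dE_-=2(\eta+c)\,d\eta\qquad\text{on the axis.}\tag{3.7}$$

At a critical point on the axis, rotational symmetry and (2.7) show that the Hessian has eigenvalues $E''$, $3-\frac12E''$, $3-\frac12E''$. So the critical point of $E_-$ at $\eta=-c$ is nondegenerate, which proves (c). A solution of $\Psi'=c$ is a nondegenerate critical point of $E_+$ unless $\Psi''\in\{0,3\}$.

Since $U<1$, we have $\Psi(0)>\frac12$. Taking $\eta_1=\rho_1=1$ in (3.4) and expanding at the axis gives $U(0,1)\ge\frac12$, so $\Psi(1)\le\frac12$. Since $\lambda\ge(\eta-L)^2$ for $\eta>L$, the function $\Psi$ tends to infinity. Thus the odd function $\Psi'$ is negative somewhere in $(0,1)$ and positive at a later point. It follows that $\Psi'=c$ has at least three solutions whenever $|c|$ is small.

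The function $\Psi''$ is analytic and nonconstant. So we can choose a small $c\ne0$ for which all these solutions are nondegenerate. No two of them are opposite, because $\Psi'$ is odd and $c\neq0$. By Lemma 3.2, $\lambda$ is strictly increasing in $|\eta|$. Hence the values of $V_0$ at these points are distinct, which proves (b). ∎

## 4. Fillings of the 3-sphere

Apply Theorem 2.1 to the metric of Theorem 3.1, choosing $\gamma_0$ of positive scalar curvature. In local coordinates $\gamma_{m,1}$ converges smoothly to $\gamma_0$ as $m\to0$. So for small $m$ it is a metric of positive scalar curvature on $S^3$.

**Proof of Theorem A**

Take $N=1$ and $\sigma_1=1$, and let $p_1$ be each of the three critical points of $E_+$ in turn. In each case, removing a small invariant ball around the fixed point leaves a circle bundle over $S^2\times[0,1]$, which is a collar. So $X$ is diffeomorphic to $B^4$.

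We thus have three nondegenerate fillings of the same class $[\gamma_{m,1}]$ on the ball. By (2.8) and Theorem 3.1(b), they have different values of $\sup|W|$ when $m$ is small, so they are pairwise non-isometric. By (2.8) and (0.1), their renormalized volumes tend to zero. By Theorem 1.1, these properties persist on a neighbourhood of $[\gamma_{m,1}]$. This proves the theorem for $\ell=3$.

For general $\ell$, perturb the boundary metric so that it is flat near two points, as explained after Proposition 1.3. Keep two of the fillings, $g'$ and $g''$, with $\sup|W_{g'}|\ne\sup|W_{g''}|$. For some $p\ge4$ the integrals $I'=\int|W_{g'}|^p$ and $I''=\int|W_{g''}|^p$ are then different. The proof of (1.4) applies unchanged with the exponent $p$.

Form the class $[\gamma_\epsilon]$ on the connected sum of $\ell$ copies of $S^3$. For $0\le j\le\ell$, fill $j$ of the summands with $g'$ and the others with $g''$. Proposition 1.3 gives $\ell+1$ nondegenerate fillings of this one positive class, all on $B^4$. Their integrals $\int|W|^p$ tend to the distinct numbers $jI'+(\ell-j)I''$, so they are pairwise non-isometric for small $\epsilon$. Theorem 1.1 extends the conclusion to a neighbourhood of $[\gamma_\epsilon]$. ∎

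**Proof of Theorem B**

Let $X$ fill a positive class on $S^3$. By Witten and Yau [WY], the map $\pi_1(\partial X)\to\pi_1(X)$ is onto. Hence $\hat X=X\cup B^4$ is simply connected.

We now argue as Gursky and Han [GuH] do in higher dimensions. By [CQY, Theorem 2.2], $X$ has a metric of positive scalar curvature whose boundary is totally geodesic and has positive scalar curvature. By Marques [M], the boundary metric can be joined to a round metric through metrics of positive scalar curvature. It therefore extends to a metric of positive scalar curvature on $B^4$ that is a product near the boundary [GL]. The union is a $C^{1,1}$ metric on $\hat X$, and mollifying it gives a smooth metric of positive scalar curvature.

If $\hat X$ is spin, its signature vanishes by Lichnerowicz's theorem, so its intersection form is a sum of hyperbolic planes. Otherwise the form is odd. It is then diagonal, by Donaldson [D] in the definite case and by the classification of indefinite forms in the remaining case. By Freedman [F], $\hat X$ is homeomorphic to a manifold in (0.2).

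For the converse, apply Theorem 2.1 with $N=3$. Use the critical point of $E_-$ and two critical points of $E_+$ different from it. Then $\bar\sigma=1$, so we get a nondegenerate filling $X$ of the positive class $[\gamma_{m,1}]$.

Join the first point to the other two by arcs that leave it in opposite directions and are otherwise disjoint. Their preimages are two spheres meeting transversally at one point, and $X$ is a regular neighbourhood of their union. A neighbourhood of either sphere is bounded by a circle bundle over $S^2$ of Chern number $1-1=0$. Both spheres therefore have self-intersection zero, and
$$X\cong(S^2\times S^2)\setminus B^4.$$

Lemma 1.2 provides nondegenerate fillings of positive classes on $\mathbb{CP}^2\setminus B^4$, with either orientation. Hyperbolic space accounts for $S^4$. Proposition 1.3, together with the remark following it, now gives every manifold in (0.2). ∎
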